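\documentclass[10pt,conference,a4paper]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\teq}{\mathbin{\triangleq}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\zero}{\mathtt{0}}
\newcommand{\one}{\mathtt{1}}
\newcommand{\bin}{\{\zero,\one\}}
\newcommand{\dig}{\{0,1,2\}}
\newcommand{\seq}[1]{\mathbf{#1}}
\newcommand{\eps}{\varepsilon}

\title{Exponentially Many Independent Word Equations\\
via Stateful Differentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We study systems of word equations in which no equation follows from the
  others. Such independent systems are always finite, and the best known
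  lower bound on their maximal size, from 1996, is $\Omega(n^4)$ for $n$
  unknowns. We construct independent systems of $\Omega(3^n/\sqrt n)$
  equations. The equations are generated by a stateful computation whose
  derivative is multiplied by an explicit polynomial at each step, and
  unrolling this derivative tells us which of them a given assignment solves.
  Exponential lower bounds for chains of equations and for test sets follow.

  We also give an independent system of three equations in three unknowns
  that has a nonperiodic solution. This refutes a conjecture going back to
  Culik and Karhum\"aki in 1983. Both constructions work in free semigroups as
  well as in free monoids.
\end{abstract}

\section{Introduction}\label{sec:intro}

Questions about codes, morphisms and string transducers often come down to
\emph{word equations}. An equation such as
$$xyz = zyx$$
asks for words that can be substituted for the unknowns $x,y,z$ so that the two
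sides become the same word. Powers of a single word always solve this
particular equation, and such solutions are called \emph{periodic}. It also has
nonperiodic solutions, like $x=\zero$, $y=\one$, $z=\zero\one\zero$.

A system of equations is \emph{independent} if deleting any one equation
enlarges its set of solutions. In linear algebra, an independent homogeneous
system in $n$ unknowns has at most $n$ equations. For words, the compactness
theorem conjectured by Ehrenfeucht and proved by Albert and Lawrence
\cite{AL85} and by Guba \cite{Guba86} says that an independent system in
finitely many unknowns is finite. It gives no bound on the size.

Large independent systems have been hard to find. Karhum\"aki and Plandowski
\cite{KP96} built systems of size $\Omega(n^4)$, and of size $\Omega(n^3)$ if
the unknowns must take nonempty values. To our knowledge these exponents have
not been improved; see \cite{KS11,Saa19survey} for surveys. This leaves a basic
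question: \textbf{Is the size of an independent system of word equations
bounded by a polynomial in the number of unknowns?} Already for three unknowns
there is an old problem. Culik and Karhum\"aki \cite{CK83} asked whether three
independent equations can have a common nonperiodic solution, and the statement
that they cannot is known as their conjecture.

We show that no polynomial is a bound, and neither is $2^n$. We also show that
the conjecture on three unknowns is false.

Our method has a parallel in the work of Sprunger and Katsumata on differentiating
causal computations \cite{SK19}. They observe that the derivative of a stateful
computation is again a stateful computation. It runs a copy of the original and
uses it to update a second, linear, part of the state. One can therefore
understand the derivatives of all the unrollings of a computation by
differentiating a single step.

We study a computation whose state is a family of equations. The
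derivative of an equation at an assignment is a polynomial that vanishes exactly
when the assignment is a solution. We design one step so that it replaces each
equation $E$ by three equations $E_0,E_1,E_2$, with one more unknown, whose
derivatives at suitable assignments satisfy
\begin{equation}\label{eq:idea}
  D(E_c)=\mu_c\cdot D(E).
\end{equation}
The value of the new unknown decides which multipliers $\mu_c$ vanish. After
$m$ steps we have $3^m$ very long equations, but the derivative of each is a
product whose zeros we can read off.

\textbf{Outline.} We first set up the derivative of an equation
(definition~\ref{def:deriv}) and a retiming operation that removes empty values
from solutions (lemma~\ref{lem:retime}). Our first contribution is the step
just described (definition~\ref{def:step}). We compute its derivative
(proposition~\ref{prop:step}) and unroll it (theorem~\ref{thm:unroll}). This
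gives at least $3^{n-2}/(2\sqrt{n-2})$ independent equations in $n\ge3$
unknowns (theorem~\ref{thm:main}), chains of length $3^{n-2}$
(theorem~\ref{thm:chain}), and languages with no small test set
(corollary~\ref{cor:test}).

Our second contribution is the counterexample in three unknowns
(theorem~\ref{thm:three}). It uses equations of the same shape, and it is short
enough to verify by substitution.

\section*{Related Work}

The lower bounds of Karhum\"aki and Plandowski \cite{KP96} rest on word
identities that hold for a few small exponents and then fail, together with the
fact that the empty word commutes with everything. We use the second device as
well. Saarela \cite{Saa19powers} limited how far the first can be pushed: if
$s_0^k=s_1^k\cdots s_r^k$ holds for three positive values of $k$, then the words
$s_i$ commute. Karhum\"aki and Saarela \cite{KS11} study the related notion of
chains. The new ingredient here is a step that can be iterated, because one
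fresh unknown serves all existing equations at once.

In free groups, independent systems in a fixed number of unknowns can be
arbitrarily large \cite{AL86}. There the commutator of two relations holds
whenever either relation does. Commutators need inverses, and
equation~\eqref{eq:idea} is a substitute for them that costs one unknown per
level.

For three unknowns, Harju and Nowotka \cite{HN03} and Czeizler and Karhum\"aki
\cite{CzK07} restricted the form that a counterexample to the
Culik--Karhum\"aki conjecture could take. Nowotka and Saarela \cite{NS22} proved
that an independent system in three unknowns has at most $18$ equations, and at
most $17$ if it has a nonperiodic solution. The largest earlier examples with a
nonperiodic solution that we know of have two equations.

We owe our building blocks to the study of equations with constants $a,b$ and
one unknown $y$ \cite{LP11,NS22}. A known example in that literature is
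\begin{equation}\label{eq:two}
  y\,ayb\,ab=ab\,ayb\,y,
\end{equation}
which has exactly two solutions, the empty word and $ab$. Two of the three
equations in our step are modelled on it. Nowotka and Saarela \cite{NS22} found
an equation with exactly three solutions, and the first two equations in
section~\ref{sec:three} are variations on theirs.

The derivative we use is a specialization of Fox's free derivative
\cite{Fox53}. As an encoding of words by polynomials it is well established.
Ruohonen \cite{Ruo08} uses such an encoding to compare iterated morphisms.
Saarela \cite{Saa15} and Holub and \v{Z}emli\v{c}ka \cite{HZ15} use it to bound
certain independent systems from above in terms of the lengths of their
equations.

With Sprunger and Katsumata \cite{SK19} we share the idea of differentiating a
computation one step at a time, with a state whose type may grow, and the idea
of retiming. We work directly with words and do not need their categorical
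theorems. Apart from a standard estimate for binomial coefficients, our proofs
are self-contained.

\section*{Preliminaries}

The empty word is $\eps$, and $|u|$ is the length of $u$. Let $\Xi$ be a finite
set of \emph{unknowns}. An \emph{equation} is a pair $(U,V)$ of nonempty words
over $\Xi$, also written $U=V$. Equations contain no constants. An equation is
\emph{balanced} if each unknown occurs equally often on its two sides.

An \emph{assignment} is a monoid morphism $\varphi:\Xi^*\to\Sigma^*$ for some
alphabet $\Sigma$. It \emph{solves} $(U,V)$ if $\varphi(U)=\varphi(V)$, and
\emph{fails} it otherwise. It is \emph{nonerasing} if no unknown is sent to
$\eps$, and \emph{periodic} if all unknowns are sent to powers of one word.

A system of equations is \emph{independent} if each of its equations has a
\emph{witness}, an assignment that fails this equation and solves all the
others. A sequence of equations is a \emph{chain} if each equation has a witness
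that fails it and solves all the earlier ones. When all witnesses can be chosen
nonerasing, we speak of independent systems and chains \emph{over free
semigroups}. This is the stronger requirement.

Our unknowns will be $a,b,y_1,\ldots,y_m$, so there are $n=m+2$ of them. We call
$a$ and $b$ the \emph{base unknowns}. An assignment into $\bin^*$ is
\emph{standard} if it sends $a$ to $\zero$ and $b$ to $\one$. Standard
assignments are never periodic.

\section{Differentiating Word Equations}\label{sec:deriv}

We will be comparing long words that agree almost everywhere. It helps to record
their differences in an object that can be multiplied and factored.

\subsection{The Derivative of an Equation}

\begin{definition}\label{def:deriv}
  The \emph{derivative} of a word $u=u_0\cdots u_{\ell-1}$ over $\bin$ is
  $$\partial u\teq\sum_{j\,:\,u_j=\one}z^j\ \in\ \ZZ[z].$$
  The \emph{derivative of a balanced equation} $E=(U,V)$ at a standard
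  assignment $\varphi$ is
  $$D_\varphi(E)\teq\partial\varphi(U)-\partial\varphi(V).$$
\end{definition}

The polynomial $\partial u$ is the Fox derivative of $u$ with respect to $\one$,
with both letters then replaced by $z$. It obeys the product rule
\begin{equation}\label{eq:product}
  \partial(uv)=\partial u+z^{|u|}\partial v.
\end{equation}
A binary word is determined by its length and its derivative. The two sides of a
balanced equation always receive values of equal length, so
\begin{equation}\label{eq:faithful}
  \varphi\text{ solves }E\iff D_\varphi(E)=0.
\end{equation}

Repeated use of \eqref{eq:product} gives the form of the chain rule that we
need.

\begin{lemma}\label{lem:chain}
  Let $u_1,\ldots,u_r,v_1,\ldots,v_r$ be binary words with $|u_s|=|v_s|$ for
  all $s$. Then
  \begin{multline*}
    \partial(u_1\cdots u_r)-\partial(v_1\cdots v_r)\\
    =\sum_{s=1}^r z^{|u_1\cdots u_{s-1}|}(\partial u_s-\partial v_s).
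  \end{multline*}
\end{lemma}

Products first appear when we slide a word along a periodic background. Nothing
changes if the word matches the background, and nothing changes if we slide it
by zero.

\begin{lemma}[Sliding lemma]\label{lem:slide}
  Let $u,v$ be binary words with $|u|=\lambda$ and $|v|=r\lambda$ for an integer
  $r\ge0$. For all integers $e,k\ge0$,
  \begin{multline*}
    \partial(u^e\,v\,u^k)-\partial(u^k\,v\,u^e)\\
    =(z^{e\lambda}-z^{k\lambda})\bigl(\partial v-\partial(u^r)\bigr).
  \end{multline*}
\end{lemma}
\begin{proof}
  By lemma~\ref{lem:chain},
  $$\partial(u^evu^k)-\partial(u^{e+r+k})
    =z^{e\lambda}\bigl(\partial v-\partial(u^r)\bigr).$$
  Subtract the same identity with $e$ and $k$ exchanged.
\end{proof}

\subsection{Guarded Words and Retiming}

Our constructions are easiest to describe with the empty word as a possible
value. To transfer them to free semigroups, we recode each letter by two letters
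and let each $y_t$ emit the first letter of its successor early. This is an
analogue for words of the retiming of delay gates in \cite{SK19}. It requires
that the successor be a base unknown.

\begin{definition}\label{def:guarded}
  A word over $\{a,b,y_1,\ldots,y_m\}$ is \emph{guarded} if every occurrence of
  a $y_t$ is immediately followed by $a$ or $b$. Such a word $W$ factors
  uniquely into pieces $x$ and $y_tx$ with $x\in\{a,b\}$. Its \emph{retiming}
  $W^\sharp$ replaces each one-letter piece $x$ by $ax$ and keeps each piece
  $y_tx$.

  An equation $E=(U,V)$ is guarded if both sides are, and then
  $E^\sharp\teq(U^\sharp,V^\sharp)$.
\end{definition}

\begin{lemma}[Retiming lemma]\label{lem:retime}
  For every standard assignment $\varphi$ there is a nonerasing standard
  assignment $\varphi^\sharp$ such that, for every guarded equation $E$,
  $$\varphi\text{ solves }E\iff\varphi^\sharp\text{ solves }E^\sharp.$$
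\end{lemma}
\begin{proof}
  Let $\theta$ be the injective morphism with $\theta(\zero)=\zero\zero$ and
  $\theta(\one)=\zero\one$. Let $\varphi^\sharp$ be the standard assignment with
  $\varphi^\sharp(y_t)=\theta(\varphi(y_t))\,\zero$. For $x\in\{a,b\}$ we have
  $$\varphi^\sharp(ax)=\theta(\varphi(x)),\qquad
    \varphi^\sharp(y_tx)=\theta(\varphi(y_tx)).$$
  Hence $\varphi^\sharp(W^\sharp)=\theta(\varphi(W))$ for every guarded $W$, and
  the claim follows from the injectivity of $\theta$.
\end{proof}

Retiming adds no unknowns. From now on we may therefore use erasing assignments
freely, provided they are standard and our equations are guarded.

\section{A Stateful Construction of Equations}\label{sec:machine}

Consider first a single balanced equation $U=V$, and put $L=UV$. Cutting $L$ in
the middle and exchanging the halves gives $VU$. This rotation leaves the value
of $L$ unchanged exactly when $U=V$ is solved. If a new unknown takes a power of
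$L$ as its value, the sliding lemma turns this test into a product.

With many equations, we cannot afford a new unknown for each. We need a single
word $L$ with one cut for each equation, such that rotating at that cut tests
that equation and ignores all the others. We obtain it by letting each equation
recur in $L$ with its own prime period.

\subsection{States and Carriers}

\begin{definition}\label{def:state}
  A word is \emph{admissible} if it is guarded and begins with $a$ or $b$. A
  \emph{state} is a family of balanced equations $E_i=(U_i,V_i)$ with admissible
  sides, indexed by a nonempty finite ordered set $I$.
\end{definition}

A product of one or more admissible words is admissible.

\begin{definition}\label{def:carrier}
  Given a state, let $(p_i)_{i\in I}$ be the first $|I|$ primes, let
  $p\teq\prod_{i\in I}p_i$, and let $d_i\teq p/p_i$. For $s\in\ZZ$ put
  $$W_{i,s}\teq
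    \begin{cases}U_i&\text{if }p_i\mid s,\\ V_i&\text{otherwise,}\end{cases}
    \qquad B_s\teq\prod_{i\in I}W_{i,s},$$
  where the product is taken in the order of $I$. The \emph{carrier} of the
  state is
  $$L\teq B_0B_1\cdots B_{p-1}.$$
  Its \emph{$i$th cut} is the factorization $L=F_iG_i$ with
  $$F_i\teq B_0\cdots B_{d_i-1},\qquad G_i\teq B_{d_i}\cdots B_{p-1}.$$
\end{definition}

Since $1\le d_i<p$, the words $L$, $F_i$ and $G_i$ are all admissible.

\begin{lemma}[Rotation lemma]\label{lem:rotate}
  For every standard assignment $\varphi$ and every $i\in I$, there is a nonzero
  $\kappa\in\ZZ[z]$ such that
  $$\partial\varphi(L)-\partial\varphi(G_iF_i)=\kappa\cdot D_\varphi(E_i).$$
\end{lemma}
\begin{proof}
  As $B_{s+p}=B_s$, we have
  $$L=\prod_{s=0}^{p-1}\prod_{j\in I}W_{j,s},\qquad
    G_iF_i=\prod_{s=0}^{p-1}\prod_{j\in I}W_{j,s+d_i}.$$
  The equations are balanced, so $\ell_j\teq|\varphi(W_{j,s})|$ does not depend
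  on $s$. It is positive because $U_j$ contains a base unknown. In both
  products, the value of the factor with indices $(s,i)$ therefore starts at
  position $s\beta+o$, where $\beta=\sum_j\ell_j>0$ and $o=\sum_{j<i}\ell_j$.

  For $j\ne i$ we have $p_j\mid d_i$, so $W_{j,s}=W_{j,s+d_i}$. Thus only the
  factors with $j=i$ contribute in lemma~\ref{lem:chain}. Let $\chi(s)$ be $1$
  if $p_i\mid s$ and $0$ otherwise. The required identity then holds with
  $$\kappa=z^{o}\sum_{s=0}^{p-1}\bigl(\chi(s)-\chi(s+d_i)\bigr)z^{s\beta}.$$
  Since $p_i\nmid d_i$, the coefficient of $z^o$ in $\kappa$ is $1$.
\end{proof}

The lemma assumes nothing about whether $\varphi$ solves the other equations of
the state. This matters below, where assignments fail many equations at once.

\subsection{One Step and Its Derivative}

\begin{definition}\label{def:step}
  Let $(E_i)_{i\in I}$ be a state with carrier $L$ and cuts $L=F_iG_i$, and let
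  $y$ be a fresh unknown. For $i\in I$ and $c\in\dig$, define a word $M_{ic}$
  and an exponent $k_c$ by
  $$\begin{array}{c|ccc}
      c & 0 & 1 & 2\\ \hline
      M_{ic} & G_iF_i & F_i\,y\,G_i & F_i\,y\,G_i\\
      k_c & 2 & 2 & 1
    \end{array}$$
  The \emph{next state} is indexed by $I\times\dig$, ordered lexicographically,
  and consists of the equations
  $$E_{ic}:\qquad a\;y\,M_{ic}\,L^{k_c}\;a\ =\ a\;L^{k_c}\,M_{ic}\,y\;a.$$
\end{definition}

These equations are balanced, since one side rearranges the factors of the
other. Each side begins with $a$, and each occurrence of $y$ is followed by
$F_i$, $G_i$ or $a$. So the sides are admissible and we do obtain a state. The
outer copies of $a$ serve no other purpose.

\begin{example}
  The state with the single equation $ab=ba$ has carrier $L=abba$, cut in the
  middle. Omitting the outer copies of $a$, the next state is
  \begin{align*}
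    y\cdot baab\cdot L^2 &= L^2\cdot baab\cdot y,\\
    y\cdot ab\,y\,ba\cdot L^2 &= L^2\cdot ab\,y\,ba\cdot y,\\
    y\cdot ab\,y\,ba\cdot L &= L\cdot ab\,y\,ba\cdot y.
  \end{align*}
  Among $y=\eps,L,L^2$, the first equation holds only for $L^2$, the second for
  $\eps$ and $L^2$, and the third for $\eps$ and $L$.
\end{example}

The pattern in this example is the general one. For $c,e\in\dig$, write
$$c\sqsubseteq e\quad\text{if}\quad c=e\ \text{ or }\ (c,e)=(0,1).$$

\begin{proposition}\label{prop:step}
  In the situation of definition~\ref{def:step}, let $\varphi$ be a standard
  assignment with $\varphi(y)=\varphi(L)^e$, where $e\in\dig$. For all $i$ and
  $c$ there is $\mu\in\ZZ[z]$ such that
  $$D_\varphi(E_{ic})=\mu\cdot D_\varphi(E_i),$$
  and $\mu\ne0$ if and only if $c\sqsubseteq e$.
\end{proposition}
\begin{proof}
  Write $f=\varphi(F_i)$, $g=\varphi(G_i)$, $u=fg=\varphi(L)$,
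  $\lambda=|u|>0$, $v=\varphi(M_{ic})$ and $\delta=D_\varphi(E_i)$. The rotation
  lemma gives $\kappa\ne0$ with
  \begin{equation}\label{eq:rot}
    \partial(fg)-\partial(gf)=\kappa\delta.
  \end{equation}
  We have $|v|=r\lambda$, where $r=1$ if $c=0$ and $r=e+1$ otherwise. The two
  sides of $E_{ic}$ have values $\zero\,u^evu^{k_c}\,\zero$ and
  $\zero\,u^{k_c}vu^e\,\zero$. By \eqref{eq:product} and the sliding lemma,
  \begin{equation}\label{eq:slid}
    D_\varphi(E_{ic})=z\,(z^{e\lambda}-z^{k_c\lambda})
      \bigl(\partial v-\partial(u^r)\bigr).
  \end{equation}

  Suppose $c=0$. Then $v=gf$, and the last factor of \eqref{eq:slid} is
  $-\kappa\delta$. We take
  $$\mu=-z\kappa\,(z^{e\lambda}-z^{2\lambda}),$$
  which is nonzero exactly when $e\in\{0,1\}$.

  Suppose $c\in\{1,2\}$. Then $v=f\,(fg)^e\,g$, while $u^{e+1}=f\,(gf)^e\,g$. By
  lemma~\ref{lem:chain} and \eqref{eq:rot}, the last factor of \eqref{eq:slid}
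  is $z^{|f|}\kappa\delta\sum_{j=0}^{e-1}z^{j\lambda}$. We take
  $$\mu=z^{1+|f|}\kappa\,(z^{e\lambda}-z^{k_c\lambda})
      \sum_{j=0}^{e-1}z^{j\lambda},$$
  which is nonzero exactly when $e\notin\{0,k_c\}$. As $k_1=2$ and $k_2=1$, this
  means $e=c$.
\end{proof}

\subsection{Unrolling}

We now run the step repeatedly, starting from the equation $ab=ba$.

\begin{definition}\label{def:unroll}
  Let $S_0$ be the state consisting of $ab=ba$, indexed by the empty tuple. For
  $1\le t\le m$, let $L_t$ be the carrier of $S_{t-1}$, and let $S_t$ be the
  next state, formed with the unknown $y_t$. The equations of $S_t$ are written
  $E_{\seq c}$ with $\seq c\in\dig^t$.

  For $\seq e=(e_1,\ldots,e_m)\in\dig^m$, let $\varphi_{\seq e}$ be the standard
  assignment with
  $$\varphi_{\seq e}(y_t)\teq\varphi_{\seq e}(L_t)^{e_t}\qquad(1\le t\le m).$$
\end{definition}

This recursion is well founded because $L_t$ contains only
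$a,b,y_1,\ldots,y_{t-1}$. It is a causal computation, which reads $e_t$ at step
$t$ and emits the value of $y_t$. Proposition~\ref{prop:step} describes its
derivative as a second stateful computation. That computation stores one
polynomial for each equation and updates it linearly, with multipliers supplied
by the original.

Extend $\sqsubseteq$ to tuples coordinatewise.

\begin{theorem}\label{thm:unroll}
  For all $\seq c,\seq e\in\dig^m$, the assignment $\varphi_{\seq e}$ fails
  $E_{\seq c}$ if and only if $\seq c\sqsubseteq\seq e$.
\end{theorem}
\begin{proof}
  The derivative of $ab=ba$ at any standard assignment is
  $\partial(\zero\one)-\partial(\one\zero)=z-1$. By the definition of
  $\varphi_{\seq e}$, proposition~\ref{prop:step} applies at each of the $m$
  steps. Hence
  $$D_{\varphi_{\seq e}}(E_{\seq c})=(z-1)\,\mu_1\mu_2\cdots\mu_m,$$
  where $\mu_t\ne0$ if and only if $c_t\sqsubseteq e_t$. Since $\ZZ[z]$ has no
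  zero divisors, the theorem follows from \eqref{eq:faithful}.
\end{proof}

\section{Independent Systems, Chains and Test Sets}\label{sec:bounds}

By theorem~\ref{thm:unroll}, any set of pairwise $\sqsubseteq$-incomparable
tuples indexes an independent system. Define the \emph{weight} of a tuple to be
its number of $1$s minus its number of $0$s. Let $A_m\subseteq\dig^m$ be the set
of tuples of weight $0$ or $1$.

\begin{lemma}\label{lem:count}
  Let $m\ge1$. No two distinct elements of $A_m$ are related by $\sqsubseteq$,
  the zero tuple is not in $A_m$, and
  $$|A_m|=\sum_{r=0}^m\binom mr\binom r{\lfloor r/2\rfloor}
    \ \ge\ \frac{3^m}{2\sqrt m}.$$
\end{lemma}

We leave this count to the appendix and state our main result.

\begin{theorem}\label{thm:main}
  For every $n\ge3$ there is a system of
  $$|A_{n-2}|\ \ge\ \frac{3^{n-2}}{2\sqrt{n-2}}$$
  equations in $n$ unknowns that is independent over free semigroups and has a
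  nonerasing nonperiodic solution.
\end{theorem}
\begin{proof}
  Let $m=n-2$ and consider the equations $E_{\seq c}$ with $\seq c\in A_m$. By
  theorem~\ref{thm:unroll} and lemma~\ref{lem:count}, for each $\seq e\in A_m$
  the assignment $\varphi_{\seq e}$ fails $E_{\seq e}$ and solves all the
  others. In particular the equations are distinct. Only the zero tuple $\seq 0$
  satisfies $\seq c\sqsubseteq\seq 0$, so $\varphi_{\seq 0}$ solves the whole
  system.

  The equations are guarded and the assignments are standard. By the retiming
  lemma, the same statements hold for the equations $E_{\seq c}^\sharp$ and the
  nonerasing assignments $\varphi_{\seq e}^\sharp$. The common solution
  $\varphi_{\seq 0}^\sharp$ is standard, hence nonperiodic.
\end{proof}

The first few sizes are as follows. They pass $2^n$ at $n=8$.
$$\begin{array}{c|cccccc}
    n & 3 & 4 & 5 & 6 & 7 & 8\\ \hline
    |A_{n-2}| & 2 & 5 & 13 & 35 & 96 & 267
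  \end{array}$$

For chains we can keep all the equations.

\begin{theorem}\label{thm:chain}
  For every $n\ge3$ there is a chain over free semigroups of $3^{n-2}$ equations
  in $n$ unknowns.
\end{theorem}
\begin{proof}
  List $\dig^{n-2}$ in decreasing lexicographic order. If
  $\seq c\sqsubseteq\seq e$, then $c_t\le e_t$ for all $t$, so $\seq c$ is not
  listed before $\seq e$. By theorem~\ref{thm:unroll}, $\varphi_{\seq e}$ fails
  $E_{\seq e}$ and solves all earlier equations. Now apply the retiming lemma.
\end{proof}

Ehrenfeucht's conjecture was first stated for languages. A \emph{test set} for a
language $K$ is a subset $T\subseteq K$ such that any two morphisms into a free
monoid that agree on $T$ also agree on $K$. The compactness theorem says that
every language over a finite alphabet has a finite test set. The usual
translation from equations to languages shows how large it may have to be.

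\begin{corollary}\label{cor:test}
  For every $n\ge3$ there is a language of at least $3^{n-2}/(2\sqrt{n-2})$
  words over $2n$ letters whose only test set is the language itself.
\end{corollary}
\begin{proof}
  Take the system of theorem~\ref{thm:main}, with unknowns $\Xi$, and let
  $\overline\Xi$ be a disjoint copy of $\Xi$. Let $K$ consist of the words
  $U\overline V$ for the equations $(U,V)$ of the system. Given an assignment
  $\varphi$, let $g$ act as $\varphi$ on $\Xi$ and erase $\overline\Xi$. Let $h$
  erase $\Xi$ and send each $\overline x$ to $\varphi(x)$. Then $g$ and $h$
  agree on $U\overline V$ exactly when $\varphi$ solves $(U,V)$. If $\varphi$ is
  the witness for an equation, they agree on all of $K$ except the corresponding
  word, so every test set contains that word.
\end{proof}

\section{Three Unknowns}\label{sec:three}

For three unknowns $a,b,y$, theorem~\ref{thm:main} gives two equations, with
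witnesses that send $y$ to a word and to its square. Each of these equations has
the shape $yMw=wMy$. It holds when $y=w$, because nothing slides, and when
$y=\eps$, because $M$ then matches the background. To make room for a third
equation, we choose $M$ so that it matches a different background at one more
value of $y$.

If $W$ is a word over $\{a,b,y\}$ and $u$ is a word over $\{a,b\}$, let $W[u]$
be the result of replacing each $y$ by $u$. Put
$$P\teq ab,\qquad Q\teq aabb,\qquad H\teq ayb,$$
so that $H[\eps]=P$ and $H[P]=Q$. Define
\begin{align*}
  w&\teq PQPQP,\\
  C_1&\teq H\,y\,QPQ\,y\,H,\\
  C_2&\teq H\,y\,QP\,y\,Q\,y\,H\,y\,H\,y\,QP\,y\,Q\,y\,H.
\end{align*}

\begin{lemma}\label{lem:blocks}
  Let $v_1=QPQ$ and $v_2=QPQPPQPQ$. For $k\in\{1,2\}$,
  $$w^k=Pv_kP,\qquad C_k[\eps]=w^k,\qquad C_k[P]=v_kPv_k.$$
\end{lemma}

The substitutions are written out in the appendix.

\begin{theorem}\label{thm:three}
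  There is a system of three equations in three unknowns that is independent
  over free semigroups and has a nonerasing nonperiodic solution. Hence the
  Culik--Karhum\"aki conjecture is false, both for free monoids and for free
  semigroups.
\end{theorem}
\begin{proof}
  Consider the equations
  \begin{align*}
    R_1:&\quad y\,C_1\,w\;a=w\,C_1\,y\;a,\\
    R_2:&\quad y\,C_2\,w^2\;a=w^2\,C_2\,y\;a,\\
    R_3:&\quad y\,w\;a=w\,y\;a.
  \end{align*}
  Identify $\zero,\one$ with $a,b$, so that a standard assignment is given by
  the word substituted for $y$. We claim the following.
  $$\begin{array}{c|ccc}
      y & R_1 & R_2 & R_3\\ \hline
      \eps & \text{holds} & \text{holds} & \text{holds}\\
      w^2 & \text{fails} & \text{holds} & \text{holds}\\
      w & \text{holds} & \text{fails} & \text{holds}\\
      P & \text{holds} & \text{holds} & \text{fails}
    \end{array}$$
  We cancel the final $a$ from each equation and check the rows in turn.

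  \emph{Case $y=\eps$.} For $k\in\{1,2\}$, both sides of $R_k$ are $w^{2k}$ by
  lemma~\ref{lem:blocks}. Both sides of $R_3$ are $w$.

  \emph{Case $y=w^2$.} Both sides of $R_2$ are $w^2C_2[w^2]w^2$, and both sides
  of $R_3$ are $w^3$. In $R_1$, cancel the common prefix $w$. The left side
  continues with $w$, which begins with $ab$. The right side continues with
  $H[w^2]=aw^2b$, which begins with $aa$.

  \emph{Case $y=w$.} Both sides of $R_1$ are $wC_1[w]w$, and both sides of $R_3$
  are $w^2$. In $R_2$, cancel the common prefix $w$. The left side continues
  with $H[w]$, which begins with $aa$. The right side continues with $w$, which
  begins with $ab$.

  \emph{Case $y=P$.} For $k\in\{1,2\}$, lemma~\ref{lem:blocks} shows that the
  sides of $R_k$ are
  $$P\,(v_kPv_k)\,(Pv_kP)\quad\text{and}\quad(Pv_kP)\,(v_kPv_k)\,P.$$
  Both equal $(Pv_k)^3P$. In $R_3$, the left side $Pw$ begins with $abab$ and
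  the right side $wP$ begins with $abaa$.

  So $\{R_1,R_2,R_3\}$ is independent and has a standard solution. The words
  $Q$, $H$, $w$, $C_1$ and $C_2$ all begin with $a$, and the $y$ inside $H$ is
  followed by $b$. The three equations are therefore guarded. By the retiming
  lemma, $R_1^\sharp,R_2^\sharp,R_3^\sharp$ have the same table for four
  nonerasing standard assignments, and these are nonperiodic.
\end{proof}

\section{Conclusion and future directions}

We have built word equations with a stateful computation and determined which
assignments solve them by differentiating one step. The rotation lemma lets a
single new unknown serve every equation in the state, and the sliding lemma
makes the derivative of each new equation a product. The result is that
independent systems, chains and test sets can all be exponentially large. A
small variation on the same equations refutes the Culik--Karhum\"aki conjecture.

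We have not decided whether the size of an independent system is bounded by
\emph{any} function of the number of unknowns. As far as we know, this is open
from four unknowns on. Our step needs a fresh unknown, because its value is a
power of a word containing all the earlier ones. A way to reuse unknowns would
be a natural route to systems of unbounded size.

For three unknowns, theorem~\ref{thm:three} and \cite{NS22} place the maximal
size of an independent system with a nonperiodic solution between $3$ and $17$.
We do not know the exact value.

Finally, our equations are long. The carrier of $S_t$ has as many blocks as the
product of the first $3^t$ primes. It would be interesting to know whether
superpolynomially many independent equations can all have length polynomial in
the number of unknowns.

\onecolumn
\appendix

\subsection{Proof of lemma~\ref{lem:count}}

If $\seq c\sqsubseteq\seq e$ and $\seq c\ne\seq e$, then $\seq e$ arises from
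$\seq c$ by changing one or more $0$s to $1$s. Each change raises the weight by
$2$, so the two weights cannot both lie in $\{0,1\}$. The zero tuple has weight
$-m<0$ and is not in $A_m$.

To specify an element of $A_m$, choose the $r$ positions that do not hold a $2$.
The weight is $0$ or $1$ exactly when $\lfloor r/2\rfloor$ of these positions
hold a $0$. This gives the formula for $|A_m|$.

For the inequality, recall that $\binom{2k}{k}\ge4^k/(2\sqrt k)$ for $k\ge1$,
and that $\binom{2k-1}{k-1}=\frac12\binom{2k}{k}$. Taking $k=\lceil r/2\rceil$,
we get
$$\binom r{\lfloor r/2\rfloor}\ \ge\ \frac{2^r}{2\sqrt{\lceil r/2\rceil}}
  \ \ge\ \frac{2^r}{2\sqrt m}\qquad(1\le r\le m).$$
The inequality between the outer terms also holds for $r=0$. Therefore
$$|A_m|\ \ge\ \frac1{2\sqrt m}\sum_{r=0}^m\binom mr2^r=\frac{3^m}{2\sqrt m}.$$

\subsection{Proof of lemma~\ref{lem:blocks}}

The first identity is a regrouping:
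$$w=P\,(QPQ)\,P,\qquad w^2=P\,(QPQPPQPQ)\,P.$$
For the others we substitute factor by factor, using $H[\eps]=P$ and $H[P]=Q$.
For $C_1$ this gives
$$\begin{array}{l|ccccccc}
    C_1       & H & y    & Q & P & Q & y    & H\\ \hline
    C_1[\eps] & P & \eps & Q & P & Q & \eps & P\\
    C_1[P]    & Q & P    & Q & P & Q & P    & Q
  \end{array}$$
The second row spells $PQPQP=w$, and the third spells
$(QPQ)\,P\,(QPQ)=v_1Pv_1$. For $C_2$ it gives
$$\begin{array}{l|ccccccccccccccccc}
    C_2       & H & y    & Q & P & y    & Q & y    & H & y    & H & y    & Q & P & y    & Q & y    & H\\ \hline
    C_2[\eps] & P & \eps & Q & P & \eps & Q & \eps & P & \eps & P & \eps & Q & P & \eps & Q & \eps & P\\
    C_2[P]    & Q & P    & Q & P & P    & Q & P    & Q & P    & Q & P    & Q & P & P    & Q & P    & Q
  \end{array}$$
The second row spells $(PQPQP)(PQPQP)=w^2$, and the third spells
$(QPQPPQPQ)\,P\,(QPQPPQPQ)=v_2Pv_2$.

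\end{document}
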